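# Ramanujan duals and the spectrum of individual lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burger, Li and Sarnak showed that the spectrum of a rational homogeneous space $H\backslash G$ is automorphic. Their argument passes to a suitable tower of congruence subgroups. For a large class of maximal subgroups $H$ we show that this spectrum appears along every sequence of congruence subgroups of growing index. For $F_4$ we obtain the same conclusion when the commensurability class and the ground field vary. In particular, all but finitely many cocompact lattices in $F_{4(4)}$ have non-invariant cohomology in degree 8, the lowest degree in which it can occur.

---

Let $G$ be a semisimple group over a number field $k$, and put $G_\infty=G(k\otimes\mathbb R)$. For a closed subgroup $L$ of $G_\infty$, write $\sigma(L\backslash G_\infty)$ for the support of $L^2(L\backslash G_\infty)$ in the unitary dual $\widehat G_\infty$. The automorphic dual of [BLS] is the closure of the union of the sets $\sigma(\Gamma\backslash G_\infty)$ over all congruence subgroups $\Gamma$. For each semisimple $k$-subgroup $H$ it contains $\sigma(H_\infty\backslash G_\infty)$.

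This says that each point of $\sigma(H_\infty\backslash G_\infty)$ is nearly attained by some lattice. It says nothing about a given lattice, and in particular nothing about maximal ones. We therefore replace the union by a lower limit.

**Definition.** For a sequence of lattices $\Gamma_n$, let $\sigma_{\inf}(\Gamma_n)$ be the set of $\pi\in\widehat G_\infty$ such that every neighbourhood of $\pi$ meets $\sigma(\Gamma_n\backslash G_\infty)$ for all large $n$. We write $m(\pi,\Gamma)$ for the multiplicity of $\pi$ in $L^2(\Gamma\backslash G_\infty)$.

The tempered part of this set is understood. The theorem of DeGeorge and Wallach [DW] on towers has been extended to general sequences of congruence lattices, through Benjamini–Schramm convergence, by Abért et al. [A+], Finis and Lapid [FL], and Frączyk, Hurtado and Raimbault [FHR1, FHR2]. These results detect multiplicities proportional to the volume, so they give only upper bounds for nontempered representations.

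Lower bounds for the latter come from [BLS], from special cycles [MR, TW], or from theta series and Eisenstein residues; a recent example for $F_{4(-20)}$ is [LMW]. In these constructions one passes to covers chosen for the purpose. Our first result removes that choice.

**Theorem 1.** *Let $G$ be simply connected and absolutely almost simple, with $G_\infty$ noncompact. Let $H$ be a $k$-subgroup with $H^\circ$ semisimple, and assume:*

(a) *$H=N_G(H^\circ)$, and $\mathfrak h_{\mathbb C}$ is a maximal proper subalgebra of $\mathfrak g_{\mathbb C}$;*

(b) *over $\mathbb C$, no proper algebraic subgroup of $G$ is transitive on $G/H$;*

(c) *$H$ and $G$ have the same $k_v$-rank at every finite place $v$.*

*Let $K=\prod K_v$ be a compact open subgroup of $G(\mathbb A_f)$. Let $\Gamma_n$ be any congruence subgroups of $\Gamma_0=G(k)\cap K$ whose indices tend to infinity. Then*

(i) $\sigma(H_\infty\backslash G_\infty)\subset\sigma_{\inf}(\Gamma_n)$;

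(ii) *$m(\pi,\Gamma_n)\to\infty$ for every $\pi\in\sigma(H_\infty\backslash G_\infty)$ that is isolated in $\widehat G_\infty$.*

The $\Gamma_n$ need not be normal or nested, and their levels may be pairwise coprime.

**Example A.** By Onishchik's classification of factorizations [O], condition (b) holds whenever $G$ is symplectic or exceptional. Condition (c) holds if $H$ is split of maximal rank. So Theorem 1 applies to $\mathrm{Sp}_{2a}\times \mathrm{Sp}_{2b}<\mathrm{Sp}_{2a+2b}$ with $a\ne b$, and to $E_7A_1<E_8$.

In type $F_4$ we can also vary $\Gamma_0$ and $k$. Let $(\mathsf G,\mathsf H)$ be one of the pairs
$$(F_{4(4)},\ \mathrm{Spin}(5,4)),\qquad (F_{4(-20)},\ \mathrm{Spin}(8,1)).$$
Every lattice in $\mathsf G$ is arithmetic [M, C]. It is defined over a totally real field, its trace field.

**Theorem 2.** *Let $\Gamma_n$ be pairwise nonconjugate lattices in $\mathsf G$. If $\mathsf G=F_{4(-20)}$, assume that they are congruence lattices.*

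(i) $\sigma(\mathsf H\backslash\mathsf G)\subset\sigma_{\inf}(\Gamma_n)$.

(ii) *Suppose that the trace fields have bounded degree, or that their zeta functions satisfy the Riemann hypothesis. Then $m(\pi,\Gamma_n)\to\infty$ for every $\pi\in\sigma(\mathsf H\backslash\mathsf G)$ that is isolated in $\widehat{\mathsf G}$.*

**Example B.** Normalize the Cayley hyperbolic plane so that its Laplace spectrum is $[121,\infty)$. By [BLS, Example C], $\sigma(\mathsf H\backslash \mathsf G)$ contains the spherical representation with eigenvalue $11^2-3^2=112$. So for each $\varepsilon>0$, all but finitely many congruence quotients have an eigenvalue within $\varepsilon$ of $112$.

**Example C.** Let $\Gamma<F_{4(4)}$ be cocompact. Below degree 8, its real cohomology consists of invariant forms [VZ]. In degree 8 the invariant forms contribute the Betti number of the compact dual $F_4/\mathrm{Sp}(3)\mathrm{Sp}(1)$, which is 2.

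The discrete series of $\mathrm{Spin}(5,4)\backslash F_{4(4)}$ contains an isolated infinite-dimensional representation with cohomology in degrees 8 and 20; see [BLS] and [V]. In [BLS, Theorem 2] this is used to make $b_8$ large in some finite cover of $\Gamma$. Combined with our Theorem 2 and Matsushima's formula, it gives the following.

**Theorem 3.** *Apart from finitely many conjugacy classes, every cocompact lattice $\Gamma<F_{4(4)}$ satisfies $b_8(\Gamma)=b_{20}(\Gamma)\ge 3$. Moreover $b_8(\Gamma)$ tends to infinity with the covolume among lattices whose trace fields have bounded degree. Under the generalized Riemann hypothesis it does so among all cocompact lattices.*

We do not determine the automorphic dual itself, and we prove no new upper bound towards the Ramanujan conjectures. The finite exceptional sets are not made effective. The Riemann hypothesis is used only where stated, to supply a prime of small norm.

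We turn to the proofs. For Theorem 1 we find a small orbit of $H$ on a finite quotient, and use the fact that two different conjugates of $H$ generate $G$. For Theorem 2 we show that every maximal lattice contains an involution whose centralizer is conjugate to $\mathsf H$. Near a typical point of its fixed cycle, the lattice has no other nontrivial element of bounded size. This last step adapts two ideas from the tempered theory: the use of Borel density for invariant random subgroups in [A+], and the use of Breuillard's height gap in [FHR1].

Say that unitary representations $\rho_n$ *approximate* $\rho$ if, for any vectors $u_1,\dots,u_r$ of $\rho$, there are vectors $u_{n,1},\dots,u_{n,r}$ of $\rho_n$ with
$$\langle\rho_n(g)u_{n,i},u_{n,j}\rangle\to\langle\rho(g)u_i,u_j\rangle$$
uniformly on compact sets. It is enough to check this on a dense subspace. The relation passes to subrepresentations of $\rho$ and is preserved by induction from a lattice.

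**Lemma 1.** *Suppose that $L^2(\Gamma_n\backslash G_\infty)$ approximates the sum of $M\geq1$ copies of $\lambda$. Then the support of $\lambda$ lies in $\sigma_{\inf}(\Gamma_n)$. If $\pi$ lies in this support and is isolated in $\widehat G_\infty$, then $m(\pi,\Gamma_n)\ge M$ for large $n$.*

*Proof.* An open set $U$ meeting the support of $\lambda$ corresponds to an ideal of $C^*(G_\infty)$ on which $\lambda$ is nonzero. Choose $e$ in this ideal and a vector $u$ with $\lambda(e)u\neq0$. Approximate the $M$ copies of $u$ by vectors $u_{n,i}$. The Gram matrix of the vectors $eu_{n,i}$ tends to a positive scalar matrix. So for large $n$ the operator $e$ has rank at least $M$ on $L^2(\Gamma_n\backslash G_\infty)$, and $U$ meets the spectrum. If $U=\{\pi\}$, the ideal is an algebra of compact operators, and we take $e$ to be a projection of rank one. ∎

To prove the theorems it suffices to verify the hypothesis of Lemma 1 along a further subsequence of any given subsequence. We therefore pass to subsequences freely.

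**Proof of Theorem 1.** Write $\mathcal G,\mathcal H$ for the restrictions of scalars of $G,H$ to $\mathbb Q$, and write $K=\prod_pK_p$. Let $K(n)$ be the closure of $\Gamma_n$ in $K$. By strong approximation, $\ell^2(\Gamma_0/\Gamma_n)=L^2(K/K(n))$.

**Lemma 2.** *Along a subsequence, one of the following holds.*

(I) *For a fixed prime $p$, the image $L_n$ of $K(n)$ in $K_p$ has index tending to infinity.*

(II) *There are primes $p=p_n\to\infty$ for which the image $L_n$ of $K(n)$ in $\mathcal G(\mathbb F_p)$ is proper.*

*Proof.* For large $p$, a closed subgroup of $K_p$ that maps onto $\mathcal G(\mathbb F_p)$ equals $K_p$. Also $K_p$ is perfect, and its nonabelian composition factors are of Lie type in characteristic $p$; see [LS, Window 9].

Suppose that (I) and (II) both fail. Then the projections of the $K(n)$ have bounded index at each prime, and they are onto outside a fixed finite set of primes. So there is $p_0$ such that, for $p>p_0$, the image of $K(n)$ in $\prod_{\ell\neq p}K_\ell$ has no simple quotient in common with $K_p$. Goursat's lemma gives $K(n)\supset K_p$ for these $p$.

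For $p\le p_0$, choose open normal pro-$p$ subgroups $U_p\subset K_p$. The pronilpotent group $K(n)\cap\prod_{p\le p_0}U_p$ is the product of its projections, and these have bounded index. Hence $[K:K(n)]$ is bounded, a contradiction. ∎

**Lemma 3.** *Let $E$ be a field of characteristic zero over which $\mathcal H$ and $\mathcal G$ have the same rank. For every proper $E$-subgroup $B<\mathcal G$ there is $g\in\mathcal G(E)$ such that $Bg\mathcal H$ is not Zariski dense.*

*Proof.* If $B$ is not reductive, it lies in a proper $E$-parabolic subgroup $P$, by Borel–Tits. Choose $g\in\mathcal G(E)$ so that $P'=g^{-1}Pg$ is defined by a cocharacter of a maximal split torus contained in $\mathcal H$. Then $P'\cap\mathcal H^\circ$ is parabolic in $\mathcal H^\circ$, so $P'\mathcal H$ is closed. By (b) it is not all of $\mathcal G$.

If $B$ is reductive, its generic orbits on $\mathcal G/\mathcal H$ are closed [Lu]. A dense orbit would therefore make $B$ transitive. Over $\bar E$ the group $\mathcal G$ is a product of conjugates of $G$, and by (b) the group $B$ maps onto each factor. Since $B$ is proper, its Lie algebra projects to the graph of an isomorphism in some pair of factors. The stabilizer of a point in the first of the two copies of $G/H$ is then transitive on the second, and acts there through a group of dimension $\dim H$. This contradicts (b). ∎

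For a $G(k)$-conjugate $H'$ of $H$, let $H'_p$ denote $\mathcal H'(\mathbb Q_p)\cap K_p$ in case (I) and $\mathcal H'(\mathbb F_p)$ in case (II). Call a sequence $\rho_n$ *divergent* if

- in case (I), it consists of irreducible representations of $K_p$ and leaves every finite set;
- in case (II), each $\rho_n$ is a nontrivial irreducible representation of $\mathcal G(\mathbb F_{p_n})$.

**Lemma 4.** *Given $M$, there are $G(k)$-conjugates $H_1,\dots,H_M$ of $H$, pairwise nonconjugate under $\Gamma_0$, with the following property. Along a subsequence there are divergent sequences $\rho_{n,i}$ such that $\rho_{n,i}$ has a nonzero $L_n$-fixed vector and a nonzero $H_{i,p}$-fixed vector.*

*Proof.* At a prime $\ell$ where $\mathcal G$ splits, $\mathcal G(\mathbb Q_\ell)/\mathcal H(\mathbb Q_\ell)$ is noncompact. By strong approximation choose $g_1,\dots,g_M\in G(k)$ in distinct cosets $K_\ell\, g\,\mathcal H(\mathbb Q_\ell)$. By (a), the groups $H_i=g_iHg_i^{-1}$ are pairwise nonconjugate under $\Gamma_0$. We remain free to impose an open condition on the $g_i$ at one other prime.

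*Case* (I). We may assume that $L_n$ converges to a closed subgroup $L$ in the Hausdorff topology. An open subgroup of $K_p$ has open Frattini subgroup, so it is an isolated point for this topology. Hence $L$ is not open, and its Lie algebra $\mathfrak l$ is proper. Either the normalizer of $\mathfrak l$ is proper, or $\mathfrak l$ is an ideal and $L$ has finite image in some simple factor. In both cases $L$ lies in a proper $\mathbb Q_p$-subgroup $B$.

Take $g$ from Lemma 3, using (c), and require that $g_i\in K_pg$. Then $K_p/H_{i,p}$ has a point whose $L$-orbit has measure zero. The $L_n$-orbits of this point have measure tending to zero. Their normalized indicator functions are $L_n$-fixed unit vectors that tend weakly to zero in $L^2(K_p/H_{i,p})$. For large $n$ they therefore have a component outside any given finite set of irreducible representations. This yields $\rho_{n,i}$.

*Case* (II). Let $\mathfrak l\subset\operatorname{Lie}\mathcal G(\mathbb F_p)$ be the span of the logarithms of the elements of order $p$ in $L_n$. By Nori [N], $L_n$ contains the exponential of every nilpotent element of $\mathfrak l$. Since unipotent elements generate $\mathcal G(\mathbb F_p)$, the subspace $\mathfrak l$ is proper.

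If $\mathfrak l$ is not $\mathcal G$-invariant, let $B$ be its normalizer. Otherwise the image of $L_n$ in some simple factor has order prime to $p$. By Jordan's theorem this image has an abelian subgroup of bounded index. That subgroup centralizes a noncentral element, and we let $B$ be the centralizer of this element in $\mathcal G$. In both cases $B$ is proper, it belongs to a fixed algebraic family of subgroups, and $L_n\cap B$ has bounded index in $L_n$.

By (c), Lemma 3 applies over every nonprincipal ultraproduct of the fields $\mathbb F_p$. So for large $n$ there is $g\in\mathcal G(\mathbb F_p)$ with $\dim Bg\mathcal H<\dim\mathcal G$. These sets have bounded complexity, so
$$|L_n\,g\,\mathcal H(\mathbb F_p)|\ll p^{\dim\mathcal G-1}.$$
Thus $L_n$ is not transitive on $\mathcal G(\mathbb F_p)/H_{i,p}$. A nonconstant invariant function on this set yields $\rho_{n,i}$. ∎

**Lemma 5.** *Let $H'\ne H''$ be $G(k)$-conjugates of $H$, and let $\rho_n$ be divergent. If $P',P''$ are the projections onto the vectors of $\rho_n$ fixed by $H'_p$ and by $H''_p$, then $\|P'P''\|\to0$.*

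*Proof.* We may replace both groups by their identity components. By (a) these generate $G$. So for some $m$ the product map $(\mathcal H'\times\mathcal H'')^m\to\mathcal G$ is dominant, hence generically smooth. Let $\nu$ be the image under this map of the Haar probability measure. Then
$$\|P'P''\|^{2m-1}=\|(P'P'')^m\|=\|\rho_n(\nu)\|.$$

In case (I) the measure $\nu$ is absolutely continuous, and the Riemann–Lebesgue lemma applies.

In case (II), split the source into the smooth locus of the map and its complement. Counting points gives $\nu=\nu_1+\nu_2$, where $\nu_1$ has bounded density and $\nu_2$ has mass $O(1/p)$. Plancherel's formula gives $\|\rho_n(\nu_1)\|^2\ll1/\dim\rho_n$. Finally $\dim\rho_n\ge(p-1)/2$. ∎

We now finish the proof. The representation $\rho_{n,i}$ occurs in $L^2(K/K(n))$. In a copy of it choose an $H_{i,p}$-fixed unit vector $\xi_{n,i}$. Let $\gamma\in\Gamma_0$. If $i=j$ and $\gamma\in H_i$, then $\langle\gamma\xi_{n,i},\xi_{n,j}\rangle=1$. Otherwise $\gamma H_i\gamma^{-1}\neq H_j$, and this inner product tends to zero, by Lemma 5 and the orthogonality of inequivalent representations.

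Hence $\ell^2(\Gamma_0/\Gamma_n)$ approximates $\bigoplus_i\ell^2(\Gamma_0/\Gamma_0\cap H_i)$. After induction, $L^2(\Gamma_n\backslash G_\infty)$ approximates
$$\bigoplus_{i=1}^M L^2\big((\Gamma_0\cap H_i)\backslash G_\infty\big).$$
Each summand contains $L^2(H_\infty\backslash G_\infty)$, because $\Gamma_0\cap H_i$ is a lattice in $H_{i,\infty}$. Since $M$ is arbitrary, Lemma 1 proves Theorem 1. ∎

**Proof of Theorem 2.** We use the following standard facts from [PR].

Groups of type $F_4$ are simply connected and adjoint, and they split over every $p$-adic field. Every lattice in $\mathsf G$ lies in a group
$$\Gamma=G(k)\cap\prod_{v<\infty}P_v.\tag{1}$$
Here $k$ is totally real, $G(k_{v_0})=\mathsf G$ at one real place $v_0$, and $G$ is compact at the other real places. Each $P_v$ is the stabilizer of a vertex $x_v$ of the building, hyperspecial for almost all $v$. By the Hasse principle and strong approximation, the pair $(k,v_0)$ and the types of the $x_v$ determine $\Gamma$ up to conjugacy.

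The group $G$ is the automorphism group of a reduced Albert algebra. The Peirce reflection in a suitable diagonal idempotent is an involution $\tau\in G(k)$ whose centralizer $H$ is a form of $\mathrm{Spin}_9$, with $H(k_{v_0})=\mathsf H$. We identify $\tau$ with a fixed element of $\mathsf G$.

Since $H^1(k_v,\mathrm{Spin}_9)=1$ at finite places, the involutions of this kind form one conjugacy class in $G(k_v)$. A split maximal torus contains three of them. The root systems of their three centralizers together cover the root system of $G$. In particular $(G,H)$ satisfies (a), (b) and (c).

Suppose first that infinitely many $\Gamma_n$ lie, up to conjugacy, in one group (1). Their indices tend to infinity. For $F_{4(4)}$ the congruence kernel is finite [PR, §9.5], so the indices of their congruence closures also tend to infinity. Theorem 1 applies, and we conclude by taking invariants under the compact factors of $G_\infty$.

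Enlarging a lattice only shrinks $L^2$. So it remains to treat pairwise nonconjugate groups $\Gamma=\Gamma_n$ of the form (1). We drop the index $n$ and put $d=[k:\mathbb Q]$. Let $\mathfrak p$ be a prime of $k$ of least norm $q$, so that $q\le2^d$.

For (i) put $M=1$ and $a=0$. For (ii) let $M\ge 2$ be arbitrary and put $a=6M+2$. Let $\|\cdot\|_v$ be the operator norm for the Moy–Prasad lattice $\mathfrak g_{x_v,0}$, and define
$$\Sigma=\{g\in G(k):\ g\in P_v\text{ for }v\neq\mathfrak p,\quad \|\operatorname{Ad}g\|_{\mathfrak p}\le q^a\}.$$
This set is stable under conjugation by $\Gamma$. It meets each compact subset of $\mathsf G$ in a finite set.

Call a conjugate $\tau'$ of $\tau$ *well placed* at $v$ if two conditions hold:

- $\tau'$ lies in a split maximal torus whose apartment contains $x_v$;
- if $x_v$ is not hyperspecial, some root $\alpha$ of this torus with $\alpha(\tau')=1$ has $\alpha(x_v)\notin\mathbb Z$, the origin being a hyperspecial vertex.

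Such an element lies in $P_v$. Well placed conjugates exist, because the three root systems above cover that of $G$.

**Lemma 6.** *There are elements $\tau_i=g_i\tau g_i^{-1}\in\Sigma$, with $g_i\in G(k)$ and $1\le i\le M$, that are well placed at every finite $v\neq\mathfrak p$ and pairwise nonconjugate under $\Gamma$.*

*Proof.* The element $\tau$ is well placed at almost all places. By strong approximation we may prescribe the $P_v$-conjugacy class of $\tau_i$ at finitely many places without changing it elsewhere. For $M=1$ we take a well placed class everywhere.

For $M\ge2$ we do the same away from $\mathfrak p$. At $\mathfrak p$, take a well placed $\tau'$ and a root $\alpha$ with $\alpha(\tau')=-1$. Prescribe the class of $\tau'u_\alpha(\varpi^{-3i})$, where $u_\alpha$ is the root subgroup and $\varpi$ is a uniformizer. This element is conjugate to $\tau'$ under that root subgroup.

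We may assume that $x_{\mathfrak p}$ lies in the closed fundamental alcove. The Chevalley lattice $L$ then satisfies $\varpi L\subset\mathfrak g_{x_{\mathfrak p},0}\subset\varpi^{-1}L$. For $|t|\ge1$ the norm of $\operatorname{Ad}u_\alpha(t)$ with respect to $L$ is $|t|^2$. Therefore
$$q^{6i-2}\le\|\operatorname{Ad}\tau_i\|_{\mathfrak p}\le q^{6i+2}.$$
These norms are distinct, and conjugation by $\Gamma$ preserves them. ∎

Let $H_i$ be the centralizer of $\tau_i$, and $\mathfrak h_i$ its Lie algebra.

**Lemma 7.** *Let $C\subset\mathsf G$ be compact. For large $n$, no set $F\subset\Sigma$ that is $\mathsf G$-conjugate to a subset of $C$ generates a group whose Zariski closure has Lie algebra $\mathfrak g$ or $\mathfrak h_i$.*

*Proof.* Suppose that such an $F$ exists for infinitely many $n$, and let $\mathfrak s\in\{\mathfrak g,\mathfrak h_i\}$ be the Lie algebra in question. Implied constants depend only on $C$ and $M$.

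Breuillard's height gap theorem [B] states that if a finite set $F\subset \mathrm{GL}_N(k)$ generates a group that is not virtually solvable, then
$$\frac1d\sum_v\log^+R_v(F)\ge\varepsilon(N)>0.$$
Here $R_v$ is the joint spectral radius for the normalized absolute value at $v$. For $\operatorname{Ad}F$ only $v_0$ and $\mathfrak p$ contribute, so
$$d\ll1+a\log q.\tag{2}$$

The set $F$ acts absolutely irreducibly on $\mathfrak s$. So $\operatorname{End}(\mathfrak s)$ has a basis $w_1,\dots,w_r$ of words in $F$ of length at most $52^2$. Let $k_0$ be the field generated by the traces on $\mathfrak s$ of the words of length at most $3\cdot52^2$. The trace form is nondegenerate, so $k_0$ contains the structure constants of this basis and the coordinates of the elements of $F$. Hence it contains the traces of all words.

We claim that $k_0=k$. Otherwise a second real place agrees with $v_0$ on $k_0$, and all these traces are at most 52 in absolute value at $v_0$. By trace duality the words in $F$ are then bounded on $\mathfrak s\otimes_{v_0}\mathbb R$. So they lie in a compact group, which is Zariski closed. This is impossible, since $\mathsf G$ and $\mathsf H$ are noncompact.

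Multiply the generators of $k_0$ by a bounded power of $q$. They become algebraic integers all of whose conjugates are at most $e^{O(d)}$. An integral combination of at most $d$ of them, with coefficients at most $d^2$, generates $k$. Thus $\log|\operatorname{disc}k|\ll d^3$. Under the Riemann hypothesis for $\zeta_k$ this gives $q\ll d^6$ by [LO], and then (2) bounds $d$. If $a=0$, then (2) bounds $d$ directly.

So $d$ is bounded under each of our hypotheses. Hence $q$ is bounded, and there are only finitely many possibilities for $k$ and for the nonzero number
$$\delta=\det\big(\operatorname{tr}(w_jw_l)\big).$$

Finally, let $v\ne\mathfrak p$ be a place where $x=x_v$ is not hyperspecial. The set $F$ preserves the lattices
$$\mathfrak s_v\cap\mathfrak g_{x,0}\ \supsetneq\ \mathfrak s_v\cap\mathfrak g_{x,0+}\ \supsetneq\ \varpi(\mathfrak s_v\cap\mathfrak g_{x,0}).$$
The first inclusion is strict on the Lie algebra of the torus. The second is strict on a root space with $\alpha(x)\notin\mathbb Z$, and $\mathfrak s_v$ has such a root space because $\tau_i$ is well placed. So the $w_j$ span a proper sublattice of $\operatorname{End}(\mathfrak s_v\cap\mathfrak g_{x,0})$. That lattice is self-dual for the trace form, so $v$ divides $\delta$.

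Only finitely many systems of types can therefore occur. This contradicts the assumption that the lattices are pairwise nonconjugate. ∎

Fix $i$. For $h\in\mathsf H$ put
$$\Lambda(h)=(g_ih)^{-1}\,\Sigma\, g_ih.$$
This set contains $\tau$. It depends only on the class of $h$ in $(g_i^{-1}\Gamma g_i\cap\mathsf H)\backslash\mathsf H$, to which we give the invariant probability measure.

**Lemma 8.** *For every compact $C\subset \mathsf G$, the probability that $\Lambda(h)\cap C\subset\{1,\tau\}$ tends to 1.*

*Proof.* Here $\mathfrak g$ and $\mathfrak h$ denote the real Lie algebras of $\mathsf G$ and $\mathsf H$. For a compact set $C\ni\tau$, let $\Delta$ be the group generated by $\Lambda(h)\cap C$. Attach to it a triple $T(h,C)=(\mathfrak a,\mathfrak z,\mathfrak k)$ of subalgebras of $\mathfrak g$, as follows.

- $\mathfrak a$ is the Lie algebra of the Zariski closure of $\Delta$.
- $\mathfrak z=\mathfrak g^\Delta$, which is contained in $\mathfrak h$.
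- If $\mathfrak a=\mathfrak z=0$, then $\Delta$ is finite and fixes exactly one point of the symmetric space, and $\mathfrak k$ is the isotropy algebra of that point. Otherwise $\mathfrak k=0$.

As $C$ grows, $\mathfrak a$ increases and $\mathfrak z$ decreases. If neither changes, the triple does not change.

Let $C_j$ be an increasing sequence of compact sets containing $\tau$ whose interiors exhaust $\mathsf G$. Put $T_j=T(h,C_j)$. The sequence $(T_j)$ is a random point of a product of Grassmannians, which is compact and metrizable. We may assume that its law converges to a measure $\mu$ as $n\to\infty$. The relations just listed are closed conditions, so $\mu$-almost surely $T_j$ is eventually equal to a triple $T_\infty$.

We show that the law of $T_\infty$ is $\mathsf H$-invariant. Fix $h_0\in\mathsf H$ and $\eta>0$. Choose $j$ with $\mu(T_j=T_\infty)>1-\eta$, and then $m\ge l\ge j$ with
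$$C_j\subset h_0C_lh_0^{-1}\subset C_m.$$
The event $T_j=T_m$ depends only on dimensions. So it has probability greater than $1-\eta$ for large $n$. On this event
$$T(hh_0,C_l)=\operatorname{Ad}(h_0^{-1})\,T(h,h_0C_lh_0^{-1})=\operatorname{Ad}(h_0^{-1})\,T(h,C_j).$$
Since $hh_0$ and $h$ have the same law, it follows in the limit that the law of $T_\infty$ is within $3\eta$ of its translate in total variation. As $\eta$ is arbitrary, invariance follows.

By Furstenberg's form of the Borel density theorem [F], the three components of $T_\infty$ are almost surely $\mathsf H$-invariant. As an $\mathsf H$-module, $\mathfrak g$ is the sum of $\mathfrak h$ and the 16-dimensional spin module, and the latter is not a subalgebra. So each component is $0$, $\mathfrak h$ or $\mathfrak g$.

The Killing form is negative semidefinite on $\mathfrak k_\infty$, so $\mathfrak k_\infty=0$.

Both $\mathfrak h$ and $\mathfrak g$ are isolated among the $\tau$-stable subspaces of $\mathfrak g$. If $\mathfrak a_\infty$ were nonzero with positive probability, then for some $j$ and all large $n$ there would be an $h$ with $\mathfrak a_j\in\{\mathfrak h,\mathfrak g\}$. Lemma 7 excludes this, so $\mathfrak a_\infty=0$.

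Since $\mathfrak a_\infty=\mathfrak k_\infty=0$, we have $\mathfrak z_\infty\ne0$, and hence $\mathfrak z_\infty=\mathfrak h$. Therefore $\mathfrak z_j=\mathfrak h$ for all $j$, almost surely. This again is a condition on dimensions. So with probability tending to 1, the set $\Lambda(h)\cap C_j$ lies in the centralizer of $\mathfrak h$, which is $\{1,\tau\}$. ∎

It remains to pass from this geometric statement to the spectrum. Let $Z$ be the disjoint union of the spaces $Z_i=(\Gamma\cap H_i)\backslash\mathsf G$. There are two equivariant maps
$$\phi:Z\to\mathsf H\backslash\mathsf G,\qquad \psi:Z\to\Gamma\backslash\mathsf G.$$
On $Z_i$, the map $\phi$ sends $z$ to $\mathsf Hg_i^{-1}z$, and its fibres have finite volume $V_i$. The map $\psi$ is the natural covering. Pulling back by $\phi$ and multiplying by $V_i^{-1/2}$ on $Z_i$ embeds $M$ copies of $L^2(\mathsf H\backslash\mathsf G)$ isometrically in $L^2(Z)$.

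Let $D$ be the image in $\mathsf H\backslash\mathsf G$ of a compact set $C_0$. Call a point of $\phi^{-1}(D)$ *bad* if another point of $\phi^{-1}(D)$ has the same image under $\psi$.

Suppose that the point $g_ihc\in Z_i$ is bad, where $h\in\mathsf H$ and $c\in C_0$. Then
$$\gamma g_ihc=g_jh'c'$$
for some $\gamma\in\Gamma$, $h'\in\mathsf H$ and $c'\in C_0$, where $j\ne i$ or $\gamma\notin H_i$. By Lemma 6, $\gamma^{-1}\tau_j\gamma$ is an involution in $\Sigma$ different from $\tau_i$. Its conjugate by $(g_ih)^{-1}$ is $cc'^{-1}\tau c'c^{-1}$. This is an element of $\Lambda(h)\setminus\{1,\tau\}$ lying in a compact set that depends only on $C_0$. By Lemma 8, the bad points of $Z_i$ have measure $o(V_i)$.

Now take finitely many compactly supported continuous functions on $M$ copies of $\mathsf H\backslash\mathsf G$, and a compact set $Q\subset\mathsf G$ containing 1. Choose $D$ to contain the supports of all their $Q$-translates. Embed these functions in $L^2(Z)$ and set them equal to zero at the bad points. This changes them by $o(1)$ in $L^2$.

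Let $f,f'$ be two of the resulting functions, and let $\psi_*$ denote summation over the fibres of $\psi$. Each point where $f'\neq0$ is the only point of $\phi^{-1}(D)$ in its fibre. Hence
$$\langle g\,\psi_*f,\ \psi_*f'\rangle=\langle gf,f'\rangle\qquad(g\in Q).$$
Letting $Q$ grow slowly with $n$, we see that $L^2(\Gamma_n\backslash\mathsf G)$ approximates $M$ copies of $L^2(\mathsf H\backslash\mathsf G)$. Lemma 1 now gives Theorem 2, and with it Theorem 3. ∎

## References

[A+] M. Abért, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, *On the growth of $L^2$-invariants for sequences of lattices in Lie groups*, Ann. of Math. 185 (2017).

[B] E. Breuillard, *A height gap theorem for finite subsets of $GL_d(\overline{\mathbb Q})$ and nonamenable subgroups*, Ann. of Math. 174 (2011).

[BLS] M. Burger, J.-S. Li, P. Sarnak, *Ramanujan duals and automorphic spectrum*, Bull. Amer. Math. Soc. 26 (1992), 253–257.

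[C] K. Corlette, *Archimedean superrigidity and hyperbolic geometry*, Ann. of Math. 135 (1992); M. Gromov, R. Schoen, *Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[DW] D. DeGeorge, N. Wallach, *Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$*, I, II, Ann. of Math. 107 (1978), 109 (1979).

[F] H. Furstenberg, *A note on Borel's density theorem*, Proc. Amer. Math. Soc. 55 (1976).

[FHR1] M. Frączyk, S. Hurtado, J. Raimbault, *Topological complexity of arithmetic locally symmetric spaces*, 2022.

[FHR2] M. Frączyk, S. Hurtado, J. Raimbault, *Benjamini–Schramm convergence of arithmetic locally symmetric spaces*, arXiv:2602.01784.

[FL] T. Finis, E. Lapid, *An approximation principle for congruence subgroups II: application to the limit multiplicity problem*, Math. Z. 289 (2018).

[LMW] B. Liu, D. B. McReynolds, B. Wen, *Complex-hyperbolic cycles and Betti-number growth for cocompact lattices in $F_4^{-20}$*, arXiv:2612.49743.

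[LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in Algebraic Number Fields, Academic Press, 1977.

[LS] A. Lubotzky, D. Segal, *Subgroup Growth*, Birkhäuser, 2003.

[Lu] D. Luna, *Sur les orbites fermées des groupes algébriques réductifs*, Invent. Math. 16 (1972).

[M] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[MR] J. Millson, M. S. Raghunathan, *Geometric construction of cohomology for arithmetic groups I*, Proc. Indian Acad. Sci. 90 (1981).

[N] M. Nori, *On subgroups of $GL_n(\mathbb F_p)$*, Invent. Math. 88 (1987).

[O] A. L. Onishchik, *Decompositions of reductive Lie groups*, Math. USSR Sb. 9 (1969); *Topology of Transitive Transformation Groups*, Barth, 1994.

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[TW] Y. L. Tong, S. P. Wang, *Geometric realization of discrete series for semisimple symmetric spaces*, Invent. Math. 96 (1989).

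[V] D. Vogan, *Isolated unitary representations*, in Automorphic Forms and Applications, IAS/Park City Math. Ser. 12, 2007.

[VZ] D. Vogan, G. Zuckerman, *Unitary representations with nonzero cohomology*, Compositio Math. 53 (1984).
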